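\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\Q{\mathbb{Q}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
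\def\cX{\mathcal{X}}
\def\p{\mathfrak{p}}
\def\eps{\varepsilon}
\def\nm{\lvert\cdot\rvert}

\title[Deligne's conjecture for odd symmetric powers]{On Deligne's conjecture for odd symmetric power $L$-functions of $\GL_2$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's conjecture, in automorphic form, for all odd symmetric power $L$-functions of cohomological Hilbert cusp forms whose weights are at least $3$. Over an arbitrary number field, we prove it for the third, fifth and seventh symmetric powers at all non-central critical points. The main tool is an algebraicity theorem for $\GL_{N+1}\times\GL_N$ in which neither representation has to be cuspidal.
\end{abstract}

\maketitle

\section{Introduction}

Deligne's conjecture \cite{Del} predicts that a critical value of a motivic $L$-function is an algebraic multiple of a determinant of periods. For a symmetric power of a motive of rank two, this determinant is a monomial in the periods of the motive itself. The prediction therefore makes sense for cohomological cusp forms on $\GL_2$ over a number field $F$, whether or not a motive is available. For odd powers $\Sym^n$ of non-dihedral forms, the earlier results include the following:
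\begin{itemize}
\item $n=1$: Shimura \cite{Shi}, and Hida \cite{Hid} for arbitrary $F$.
\item $n=3$: Garrett--Harris \cite{GH}, Chen \cite{Ch3}.
\item $n=5$, $F=\Q$, weight at least $6$: Chen \cite{Ch1}.
\item All $n$, $F=\Q$, weight at least $5$: Chen \cite{Ch2}.
\end{itemize}
Over other fields there are also formulas in terms of periods of the symmetric power lifts themselves, due to Raghuram \cite{Rag} and Grobner--Raghuram \cite{GR}. Here we obtain Deligne's monomial over general base fields.

\subsection{Main results}

Let $F$ be a number field of degree $d$ with adele ring $\A$. Let $\Pi$ be a cuspidal automorphic representation of $\GL_2(\A)$ of weight $((\kappa_\tau)_\tau;w)$. Here $\tau$ runs over the embeddings $F\to\C$, and the $\kappa_\tau\ge2$ are integers congruent to $w+1$ modulo $2$. This means that the Langlands parameter of $\Pi$ at $\tau$ restricts on $\C^\times$ to the two characters
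\[
z\mapsto z^{-x}\bar z^{\,x-w},\qquad x=\tfrac12(w\pm k_\tau),\quad k_\tau=\kappa_\tau-1 .
\]
The central character of $\Pi$ is then $\omega=\omega_0\nm^{-w}$ with $\omega_0$ of finite order. The twists $\Pi\otimes\nm^{-1/2}$ are exactly the cohomological cuspidal representations whose central character is a power of the norm up to finite order. This condition on the central character is automatic unless $F$ contains a CM field. An elliptic newform $f$ of weight $\kappa$ corresponds to $w=\kappa-1$ and $L(s,\Pi)=L(s,f)$. All $L$-functions in this paper are products over the finite places.

A \emph{signature} is a family of signs indexed by the real places of $F$. For a finite order Hecke character $\chi$ and an integer $m$, put $\eps(m,\chi)=((-1)^m\chi_v(-1))_v$. Let $G(\chi)$ be the Gauss sum of the primitive Dirichlet character attached to $\chi|_{\A_\Q^\times}$. Given quantities $x$ and $y\ne0$ built from automorphic data, let $x_\sigma$ and $y_\sigma$ be the same quantities for the $\sigma$-conjugate data. We write
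\[
x\sim y\quad\text{if}\quad \sigma(x/y)=x_\sigma/y_\sigma\ \text{ for all }\sigma\in\Aut(\C).
\]
By \cite{Shi}, \cite{Hid} (see Theorem \ref{T:known}(1)), there are periods $c^\eps(\Pi)\in\C^\times$ such that
\begin{equation}\label{E:GL2}
L(m,\Pi\otimes\chi)\sim(2\pi i)^{dm}\,G(\chi)\,c^{\eps(m,\chi)}(\Pi)
\end{equation}
for all $\chi$ and all critical $m$. This determines them up to $\sim$, since non-zero twisted values exist for every signature \cite{Roh}.

Let $n=2r+1\ge3$, and put $r_+=\frac{(r+1)(r+2)}2$ and $r_-=\frac{r(r+1)}2$. The critical points of $L(s,\Sym^n\Pi\otimes\chi)$ are the integers $m$ with
\begin{equation}\label{E:critical}
-\tfrac{k_\tau}2<m-\tfrac{nw}2\le\tfrac{k_\tau}2\quad\text{for all }\tau .
\end{equation}
The center is $\frac{nw+1}2$. Deligne's period is (see \cite[Proposition 7.7]{Del} and Appendix \ref{S:appendix})
\[
c^\eps(\Sym^n\Pi)=c^\eps(\Pi)^{r_+}\,c^{-\eps}(\Pi)^{r_-}\,\bigl((2\pi i)^{-dw}G(\omega_0)\bigr)^{r_-}.
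\]

\begin{conj}[Deligne]\label{C:Deligne}
Let $\chi$ be a finite order Hecke character, $m$ a critical point, and $\eps=\eps(m,\chi)$. For all $\sigma\in\Aut(\C)$,
\[
\sigma\left(\frac{L(m,\Sym^n\Pi\otimes\chi)}{((2\pi i)^{dm}G(\chi))^{r+1}\,c^\eps(\Sym^n\Pi)}\right)
=\frac{L(m,\Sym^n{}^\sigma\Pi\otimes{}^\sigma\chi)}{((2\pi i)^{dm}G({}^\sigma\chi))^{r+1}\,c^\eps(\Sym^n{}^\sigma\Pi)} .
\]
\end{conj}

Our main result is the following.

\begin{thm}\label{T:main}
Assume $\kappa_\tau\ge3$ for all $\tau$.
\begin{itemize}
\item[(1)] If $F$ is totally real, then Conjecture \ref{C:Deligne} holds for every odd $n$, at every critical point.
\item[(2)] If $F$ is arbitrary and $n\in\{3,5,7\}$, then Conjecture \ref{C:Deligne} holds at every non-central critical point. It holds at a central critical point $m$ provided that
\[
L(m,\Sym^r\Pi\times\Sym^{r-1}\Pi\otimes\omega\chi)\ne0.
\]
\item[(3)] The conclusions of {\rm(2)} hold for any $F$ and any $n=2r+1$ such that $\Sym^a\Pi$ is cuspidal automorphic for all $a\le r+1$.
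\end{itemize}
\end{thm}

\begin{rmk}
The condition on the weights holds exactly when a non-central critical point exists. So the theorem covers all non-central critical values of the $L$-functions in question. If some $\kappa_\tau$ equals $2$, then only the center is critical, and the $L$-values by which we divide may vanish. We do not prove the conjecture in that case, unless $\Pi$ is dihedral.
\end{rmk}

We follow Chen \cite{Ch1}, \cite{Ch2} in using cross ratios of Rankin--Selberg values to compare $\Pi$ with simpler representations of the same archimedean type. In \cite{Ch2} the cross ratios are controlled through an auxiliary cuspidal representation, which needs wide gaps between the weights. We pair two Eisenstein cohomology classes directly instead (Theorem \ref{T:RS}). To do so we remove the constant terms that cause divergence by one Hecke operator, in the spirit of Lindenstrauss--Venkatesh \cite{LV} and Beuzart-Plessis--Liu--Zhang--Zhu \cite{BLZZ}. We then show that the resulting integral is a rational cup product. For $\GL_2\times\GL_1$, periods of Eisenstein classes go back to Harder \cite{Har}. An analytic regularization in every rank is due to Ichino--Yamana \cite{IY}.

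\subsection{Notation}

Let $\psi$ be the standard additive character of $\Q\backslash\A_\Q$ composed with the trace. For $\sigma\in\Aut(\C)$, define $u_\sigma\in\widehat{\mathbb Z}^\times$ by $\sigma(\psi(x))=\psi(u_\sigma x)$ for $x\in\A_f$. Let $U_N\subset\GL_N$ be the upper unipotent subgroup. Let $\mathfrak g_N$ be the Lie algebra of $\GL_N(F_\infty)$, and $K_N^\circ$ the identity component of its standard maximal compact subgroup. Put
\[
D_N=\GL_N(F_\infty)/K_N^\circ,\qquad \cX_N=\GL_N(F)\backslash(D_N\times\GL_N(\A_f)).
\]
The cohomology of $\cX_N$ means the direct limit over all levels. If $F$ has $r_1$ real and $r_2$ complex places, put $b_N=r_1\lfloor N^2/4\rfloor+r_2N(N-1)/2$. Then $b_{N+1}+b_N=\dim D_N$. Haar measures at finite places give volume one to the integral points. Functorial lifts are understood to match Langlands parameters at every place.

\section{Algebraicity of Rankin--Selberg $L$-functions of isobaric representations}

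\subsection{Tamely isobaric representations}

Let $\cT_N$ be the set of isobaric automorphic representations $\Sigma$ of $\GL_N(\A)$ with the following property. There is an integer $w(\Sigma)$ such that the parameter at each $\tau$ restricts on $\C^\times$ to a sum of characters $z^{-x}\bar z^{\,x-w(\Sigma)}$ with $N$ distinct integers $x$. We call these integers the \emph{Hodge numbers} at $\tau$. Put
\[
\Sigma^\natural=\Sigma\ \text{ for $N$ odd},\qquad \Sigma^\natural=\Sigma\otimes\nm^{-1/2}\ \text{ for $N$ even}.
\]
Then $\Sigma^\natural$ is cohomological. It is also tamely isobaric in the sense of \cite{LLS}: its cuspidal summands become unitary after a common twist. Hence it is fully induced and generic, and Eisenstein series realize it in the space of automorphic forms with non-zero Whittaker coefficient.

Applying \cite{Clo} to the summands gives conjugates ${}^\sigma\Sigma\in\cT_N$ with $w({}^\sigma\Sigma)=w(\Sigma)$. The Hodge numbers of ${}^\sigma\Sigma$ at $\sigma\tau$ are those of $\Sigma$ at $\tau$. Its parameters at the finite places are the $\sigma$-conjugates of those of $\Sigma$ \cite{He1}. So conjugation commutes with twists, isobaric sums, symmetric powers, base change and automorphic induction.

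For $\xi\in\cT_1$ with Hodge number $x_v$ at a real place $v$, put $\eps(\xi)_v=(-1)^{x_v}\xi_v(-1)$. This signature is multiplicative and invariant under $\Aut(\C)$, and $\eps(\chi\nm^m)=\eps(m,\chi)$. If $\Sigma\in\cT_2$, its parameter at a real place is induced from $\C^\times$, so its central character satisfies
\begin{equation}\label{E:odd}
\eps(\omega_\Sigma)=-1 .
\end{equation}

Let $\Sigma\in\cT_{N'}$, $\Psi\in\cT_N$ and $w'=w(\Sigma)+w(\Psi)$. We call the pair $(\Sigma,\Psi)$
\begin{itemize}
\item \emph{critical} if, whenever $x$ and $y$ are Hodge numbers of $\Sigma$ and $\Psi$ at the same $\tau$, exactly one of $x+y$ and $w'-x-y$ is negative;
\item \emph{non-central} if $w'\ne-1$;
\item \emph{balanced} if $N'=N+1$ and, at every $\tau$, the Hodge numbers $x_0<\dots<x_N$ of $\Sigma$ and $y_1>\dots>y_N$ of $\Psi$ satisfy $x_{j-1}+y_j<0\le x_j+y_j$ for $1\le j\le N$;
\item \emph{separated} if there is a finite place $\p$, of norm $q$, at which $F$, $\Sigma$ and $\Psi$ are unramified and no Satake parameter of $\Sigma_\p\times\Psi_\p$ equals $1$ or $q^{-1}$.
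\end{itemize}
A balanced pair is critical. Indeed $x_i+y_j<0$ if and only if $i<j$, and the same fact at $\bar\tau$ says that $w'-x_i-y_j<0$ if and only if $i\ge j$.

\begin{lemma}\label{L:nonzero}
If $(\Sigma,\Psi)$ is critical, then $L(s,\Sigma\times\Psi)$ is entire. If the pair is also non-central, then $L(0,\Sigma\times\Psi)\ne0$.
\end{lemma}

\begin{proof}
No sum $x+y$ equals $w'/2$. So no summand of $\Sigma$ is dual to a summand of $\Psi$ up to a power of the norm, and the completed $L$-function is entire. The archimedean factor is a product of functions $\Gamma_\C(s+e)$ with $e>0$, so it is finite at $0$. If $w'\neq-1$, then $0$ has distance at least $\frac12$ from the center $\frac{w'+1}2$. The completed function is non-zero there by the Euler product, Shahidi's theorem \cite{Sha} and the functional equation.
\end{proof}

\subsection{Betti--Whittaker periods}

For $\Sigma\in\cT_N$, let $V_\Sigma$ be the irreducible algebraic representation of $\GL_N(F\otimes\C)$ with which $\Sigma^\natural_\infty$ has cohomology. Write $\cW(\cdot)$ for Whittaker models. The lowest non-zero cohomology group is
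\[
H^{b_N}(\mathfrak g_N,K_N^\circ;\cW(\Sigma^\natural_\infty)\otimes V_\Sigma),
\]
and $\pi_0(\GL_N(F_\infty))$ acts on it without multiplicity. Every signature occurs if $N$ is even, and only $\eps(\omega_\Sigma)$ occurs if $N$ is odd \cite{Clo}, \cite{LLS}. For each $\eps$ that occurs, fix a generator of the $\eps$-eigenspace depending only on $\Sigma_\infty$ and $\eps$. It defines a $\GL_N(\A_f)$-equivariant map
\[
\Phi_{\Sigma,\eps}:\cW(\Sigma^\natural_f)\longrightarrow H^{b_N}(\cX_N,V_\Sigma).
\]
Note that $\Sigma_\infty$ and $\sigma$ determine $({}^\sigma\Sigma)_\infty$. Fix $\sigma$-linear $\GL_N(F)$-isomorphisms $V_\Sigma\to V_{{}^\sigma\Sigma}$ depending only on $V_\Sigma$ and $\sigma$, and write $\sigma$ also for the induced maps on cohomology.

We use the following fact from \cite{LLS}; see \cite{Gro} for CM fields. \emph{The map $\Phi_{\Sigma,\eps}$ is injective, and $\sigma$ carries its image onto the image of $\Phi_{{}^\sigma\Sigma,\eps}$.} The reason is that, by the decomposition along cuspidal supports \cite{FS}, the image is the whole $\eps$-part of a generalized eigenspace of the unramified Hecke algebra in degree $b_N$.

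Let $t_\sigma:\cW(\Sigma_f^\natural)\to\cW({}^\sigma\Sigma_f^\natural)$ be given by
\[
t_\sigma W(g)=\sigma\bigl(W(\operatorname{diag}(u_\sigma^{1-N},\dots,u_\sigma^{-1},1)g)\bigr).
\]
By Schur's lemma there is a unique $p_\sigma(\Sigma,\eps)\in\C^\times$ with
\begin{equation}\label{E:period}
\sigma\circ\Phi_{\Sigma,\eps}=p_\sigma(\Sigma,\eps)\,\Phi_{{}^\sigma\Sigma,\eps}\circ t_\sigma .
\end{equation}
In terms of the usual Betti--Whittaker periods it equals $\sigma(p(\Sigma,\eps))/p({}^\sigma\Sigma,\eps)$. We need only \eqref{E:period}.

\subsection{Algebraicity for $\GL_{N+1}\times\GL_N$}

For cuspidal $\Sigma$, the next theorem is due to Raghuram \cite{Rag}, Grobner \cite{Gro} and Li--Liu--Sun \cite{LLS}, and separatedness is not needed.

\begin{thm}\label{T:RS}
Let $(\Sigma,\Psi)\in\cT_{N+1}\times\cT_N$ be balanced and separated. Let $(\eps,\eps')$ be the unique pair of signatures occurring for $\Sigma$ and $\Psi$ with $\eps\eps'=(-1)^{N-1}$. For all $\sigma\in\Aut(\C)$,
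\[
\sigma\bigl(L(0,\Sigma\times\Psi)\bigr)=C_\sigma\cdot\sigma(\omega_\Psi(u_\sigma))\cdot p_\sigma(\Sigma,\eps)\,p_\sigma(\Psi,\eps')\cdot L(0,{}^\sigma\Sigma\times{}^\sigma\Psi),
\]
where $C_\sigma\in\C^\times$ depends only on $\sigma$, $\Sigma_\infty$ and $\Psi_\infty$.
\end{thm}

Before proving it we record two consequences. All $L$-values in them, and their conjugates, are non-zero by Lemma \ref{L:nonzero}.

\begin{corollary}\label{C:cross}
Let $\Sigma,\Sigma'\in\cT_{N+1}$ and $\Psi,\Psi'\in\cT_N$ satisfy $\Sigma_\infty=\Sigma'_\infty$ and $\Psi_\infty=\Psi'_\infty$. If the four pairs below are balanced, separated and non-central, then
\[
\frac{L(0,\Sigma\times\Psi)\,L(0,\Sigma'\times\Psi')}{L(0,\Sigma\times\Psi')\,L(0,\Sigma'\times\Psi)}\sim1 .
\]
\end{corollary}

\begin{proof}
The factors in Theorem \ref{T:RS} cancel.
\end{proof}

\begin{corollary}\label{C:outer}
Let $\Pi,\Pi'\in\cT_2$ have the same archimedean component and central character. Let $\Upsilon\in\cT_2$ and $\xi\in\cT_1$ satisfy $\Upsilon\boxplus\xi\in\cT_3$. Suppose that $(\Upsilon\boxplus\xi,\Pi)$ and $(\Pi,\xi)$ are balanced, separated and non-central, and likewise for $\Pi'$. Then
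\[
L(0,\Upsilon\times\Pi)\sim L(0,\Upsilon\times\Pi').
\]
\end{corollary}

\begin{proof}
By \eqref{E:odd}, the signature of $\Upsilon\boxplus\xi$ is $-\eps(\xi)$. So in Theorem \ref{T:RS} the representations $\Pi$ and $\Pi'$ carry the signature $\eps(\xi)$, both for $N=2$ and for $N=1$. Hence each of the ratios
\[
\frac{L(0,(\Upsilon\boxplus\xi)\times\Pi)}{L(0,(\Upsilon\boxplus\xi)\times\Pi')},\qquad\frac{L(0,\Pi\times\xi)}{L(0,\Pi'\times\xi)}
\]
is sent by $\sigma$ to $p_\sigma(\Pi,\eps(\xi))/p_\sigma(\Pi',\eps(\xi))$ times the conjugate ratio. Divide the first by the second.
\end{proof}

\subsection{A regularized modular symbol}\label{SS:symbol}

Put $\bG=\GL_{N+1}$ and $\bH=\GL_N$, embedded by $\iota(h)=\operatorname{diag}(h,1)$. Let $e_1,\dots,e_{N+1}$ be the standard basis. Consider the flags of proper non-zero subspaces of the form $\langle e_1,\dots,e_j\rangle$ or $\langle e_1,\dots,e_j,e_{N+1}\rangle$, with $j\geq0$. Let $\cP$ be the finite set of stabilizers in $\bG$ of non-empty flags of this kind. For $P\in\cP$, let $R_P$ be its unipotent radical, and let $I(P)\subset\{1,\dots,N\}$ be the set of dimensions in its flag. The group $P_\bH=P\cap\bH$ is a standard parabolic subgroup of $\bH$, possibly $\bH$ itself.

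Fix a finite place $\p$ of norm $q$. The Satake transform identifies the spherical Hecke algebras of $\bG(F_\p)$ and $\bH(F_\p)$ with the symmetric Laurent polynomials in $\alpha_1,\dots,\alpha_{N+1}$ and in $\beta_1,\dots,\beta_N$. Put
\[
z=\prod_{i,j}(\beta_j-q^{1/2}\alpha_i)(\beta_j-q^{-1/2}\alpha_i).
\]
This is a polynomial over $\Q$ in the $q^{N/2}\alpha_i$ and the $q^{(N-1)/2}\beta_j$, symmetric in each set. Hence $z=\sum_lf_l'\otimes f_l$ for $\Q$-valued spherical functions $f'_l$ on $\bH(F_\p)$ and $f_l$ on $\bG(F_\p)$. For a spherical vector $c$ in any smooth representation of $\bG(F_\p)$, define
\[
Tc=\sum_lf_l'\cdot(f_l\cdot c).
\]

\begin{lemma}\label{L:T}
For all $h\in\bH(F_\p)$ and $P\in\cP$, the vector $h\cdot Tc$ vanishes in the coinvariants under $R_P(F_\p)$.
\end{lemma}

\begin{proof}
The vector $Tc$ is fixed by $\bH(\mathcal O_\p)$, and $\bH(F_\p)=P_\bH(F_\p)\bH(\mathcal O_\p)$. So we may take $h=1$. We may also take $P$ maximal. Write its Levi subgroup as $M_1\times M_2$, where $M_1$ is the block not involving $e_{N+1}$. The Levi subgroup of $P_\bH$ is then $M_1\times M_2'$ with $M_2'\subset M_2$.

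After passing to coinvariants, $f_l$ and $f'_l$ act through their constant terms along $P$ and $P_\bH$. As $M_1$ commutes with $M_2$, the image of $Tc$ depends only on the image of $z$ in the tensor product of the spherical Hecke algebras of $M_2'$, $M_1$ and $M_2$. On $M_1$, the modulus characters of $P$ and $P_\bH$ differ by $|\det|^{\pm1}$. So this image is obtained by setting each variable $\beta_j$ of $M_1$ equal to $q^{\pm1/2}$ times the corresponding $\alpha_i$. The substitution kills $z$.
\end{proof}

Let $\cK\subset\bG(\widehat{\mathcal O})$ and $\cK'\subset\cK\cap\bH(\A_f)$ be factorizable open compact subgroups of $\bG(\A_f)$ and $\bH(\A_f)$, maximal at $\p$, with $\cK'$ neat. Put $X=\cX_N/\cK'$. Give it the orientation and the complete metric coming from invariant ones on $D_N$. Let $V$ and $V'$ be algebraic representations of $\bG(F\otimes\C)$ and $\bH(F\otimes\C)$, and let $\lambda:V\otimes V'\to\C$ be $\bH$-invariant.

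\begin{prop}\label{P:symbol}
There is a linear map
\[
\Theta:H^\bullet(\cX_{N+1},V)^{\cK}\longrightarrow H^\bullet_c(X,V),
\]
compatible with $\sigma$-linear isomorphisms of coefficient modules, with the following property. Let $\varpi$ on $\cX_{N+1}/\cK$ and $\varpi'$ on $X$ be closed forms of uniform moderate growth, with values in $V$ and $V'$, whose degrees add up to $\dim X$. Then $\iota^*T\varpi$ is rapidly decreasing, and
\[
\int_X\lambda\bigl(\Theta[\varpi]\cup[\varpi']\bigr)=\int_X\lambda\bigl(\iota^*T\varpi\wedge\varpi'\bigr).
\]
\end{prop}

\begin{proof}
\emph{Step 1: three kinds of cochains.} For $P\in\cP\cup\{\bG\}$, let $\cC_P$ be the complex of $P(F)$-equivariant $V$-valued cochains on $D_{N+1}\times P(\A_f)$ that are right invariant under some open subgroup of $P(\A_f)$. Here ``cochains'' has one of three meanings:
\begin{itemize}
\item[(a)] differential forms of uniform moderate growth;
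\item[(b)] all smooth differential forms;
\item[(c)] smooth singular cochains.
\end{itemize}
Since $P(F_\infty)$ is transitive on $D_{N+1}$, the complex (b) is the relative Lie algebra complex of $(\Lie P(F_\infty),P(F_\infty)\cap K_{N+1}^\circ)$ with values in $\cF\otimes V$. Here $\cF$ is the space of smooth functions on $P(F)\backslash P(\A)$. For (a) we shrink $\cF$ to the functions whose right derivatives are all bounded by multiples of one power of the height $\|p\|$.

There are natural maps (a)$\to$(b)$\to$(c), and the second is a quasi-isomorphism by de Rham's theorem. All constructions below commute with these maps. Semilinear isomorphisms of coefficient modules act on (c).

\smallskip
\emph{Step 2: acyclic subcomplexes.} For $P\in\cP$, let $\cC^0_P\subset\cC_P$ be the kernel of the projection to the $R_P(F_\p)$-coinvariants. We claim that $\cC_P^0$ is acyclic. Taking these coinvariants is exact. So it suffices to show that $R_P(F_\p)$ acts trivially on the cohomology of $\cC_P$, and it suffices to do this for (a) and (b).

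Choose normal subgroups $1=R_0\subset R_1\subset\dots\subset R_P$ of $P$ whose successive quotients are vector groups. Let $\cF_j\subset\cF$ consist of the $R_{j-1}(\A)$-invariant functions with zero constant term along $R_j$. Then
\[
\cF=\cF^{R_P(\A)}\oplus\bigoplus_{j\ge1}\cF_j ,
\]
and we must show that $\cF_j\otimes V$ has no cohomology.

Expand $f\in\cF_j$ in a Fourier series $\sum_{\nu\ne0}f_\nu$, indexed by the rational linear forms on $R_j/R_{j-1}$. Let $\square$ be minus the sum of the squares of a basis of $\Lie(R_j/R_{j-1})(F_\infty)$, acting on the right. For a suitable Euclidean norm, $\square$ multiplies $f_\nu(p)$ by $|\nu\circ\Ad p_\infty|^2$. Therefore
\begin{equation}\label{E:Fourier}
|f_\nu(p)|\le|\nu\circ\Ad p_\infty|^{-2e}\sup_{u\in R_j(F)\backslash R_j(\A)}|\square^ef(up)|\qquad(e\ge0).
\end{equation}
For given $p$, only the $\nu$ in a lattice contribute, and the denominator of this lattice is bounded polynomially in $\|p\|$. Each right derivative of $p\mapsto|\nu\circ\Ad p_\infty|^{-2}$ is bounded by a multiple of this function, uniformly in $\nu$. Apply \eqref{E:Fourier}, with one fixed large $e$, to all derivatives of $f$. It follows that $\sum_\nu|\nu\circ\Ad p_\infty|^{-2}f_\nu(p)$ lies in $\cF_j$, in both cases (a) and (b). So $\square$ is bijective on $\cF_j$.

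An abelian Lie algebra acts trivially on its own cohomology with any coefficients. Thus $\square$ is both zero and bijective on the cohomology of $\Lie(R_j/R_{j-1})(F_\infty)$ with values in $\cF_j$, and this cohomology vanishes. The same holds after tensoring $\cF_j$ with a finite-dimensional unipotent module. Now apply the Hochschild--Serre spectral sequence to $R_{j-1}\subset R_j$, and then to $R_j\subset P$. This proves the claim.

Let $\cB_P$ be the complex of functions $b:\bH(\A_f)/\cK'\to\cC_P^0$ with $b(ph)=p\cdot b(h)$ for $p\in P_\bH(\A_f)$. It is a finite direct sum of complexes of invariants of $\cC^0_P$ under compact groups. So $\cB_P$ is acyclic too.

\smallskip
\emph{Step 3: a cover of $X$.} An element $h\in\bH(\A)$ defines the adelic norm $x\mapsto\|\iota(h)^{-1}x\|$ on $F^{N+1}$. Let $s_1\ge\dots\ge s_{N+1}$ be the slopes of its canonical (Harder--Narasimhan) filtration \cite{Gra}. They are Lipschitz functions on $X$. The normed space is the orthogonal sum of $F^N$ and the line $Fe_{N+1}$, which has slope $0$. This has two consequences. First, all slopes are bounded in absolute value by $\ell=s_1-s_{N+1}$, so $\ell$ is proper on $X$. Second, each member of the filtration is either a subspace of $F^N$ or the sum of such a subspace and $Fe_{N+1}$. Put
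\[
X_0=\{\ell<2\},\qquad X_i=\{\ell>1,\ s_i-s_{i+1}>\ell/(2N)\}\quad(1\le i\le N).
\]
Then $X_1,\dots,X_N$ cover $\{\ell>1\}$. The cover $X_0,\dots,X_N$ of $X$ has a positive Lebesgue number. So it has a subordinate smooth partition of unity $\rho_0,\dots,\rho_N$ with bounded differentials.

Let $I\subset\{1,\dots,N\}$ be non-empty. Over $X_I=\bigcap_{i\in I}X_i$, the members of the filtration with dimensions in $I$ exist and are locally constant. They form an $\bH(F)$-translate of the flag of a unique $P\in\cP$. This gives a decomposition
\[
X_I=\coprod_{I(P)=I}X_P,
\]
and it identifies $X_P$ with an open subset of $P_\bH(F)\backslash(D_N\times\bH(\A_f)/\cK')$. Hence $b\in\cB_P$ defines a cochain on $X_P$: on $D_N\times\{h\}$ take the restriction of $b(h)$ to $D_N\times\{1\}$.

In case (a), the resulting form on $X_P$ is $O(\exp(-A\ell))$ for every $A$. To see this, note that its coefficients are values at $p\in P_\bH(\A)$ of finitely many functions in $\bigoplus_{j\ge1}\cF_j$. By reduction theory we may take $p=p_0a$, where $p_0$ lies in a fixed compact set and $a$ is a positive real diagonal matrix. In each block of $P$, the logarithmic norms of the entries of $\iota(a)$ are the slopes of that block up to $O(1)$. On $X_P$, every root of $R_P$ is therefore $\gg\exp(c_1\ell)$ at $\iota(a)$, while $\|p\|\ll\exp(c_2\ell)$, for constants $c_1,c_2>0$. Now use \eqref{E:Fourier} with $e$ arbitrarily large.

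\smallskip
\emph{Step 4: the map $\Theta$.} By Lemma \ref{L:T}, the rule $c\mapsto(h\mapsto(h\cdot Tc)|_P)$ is a chain map $\cC_\bG^{\cK}\to\cB_P$. For $P\subset P'$ we have $R_{P'}\subset R_P$, so restriction maps $\cB_{P'}$ to $\cB_P$. Alternating sums of restrictions give a morphism of double complexes
\[
\begin{array}{ccccccc}
\cC_\bG^{\cK}&\to&\bigoplus_{|I(P)|=1}\cB_P&\to&\bigoplus_{|I(P)|=2}\cB_P&\to&\cdots\\[3pt]
\downarrow{\scriptstyle\iota^*T}&&\downarrow&&\downarrow&&\\[3pt]
\cC(X)&\to&\bigoplus_{|I|=1}\cC(X_I)&\to&\bigoplus_{|I|=2}\cC(X_I)&\to&\cdots
\end{array}
\]
The lower row consists of $V$-valued cochains, with no growth condition imposed in case (a). By Step 2, the total complex of the upper row projects quasi-isomorphically onto $\cC_\bG^{\cK}$. The total complex of the lower row computes $H^\bullet(X,\{\ell>1\};V)$, which maps to $H_c^\bullet(X,V)$. In case (c) the composite defines $\Theta$. It is compatible with $\sigma$ by construction.

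\smallskip
\emph{Step 5: the integral.} In case (a), Step 2 lets us extend $\varpi$ to a cocycle of the upper total complex. By naturality, its image $(\iota^*T\varpi,(\zeta_I)_I)$ represents $\Theta[\varpi]$. By Step 3, the form $\iota^*T\varpi$ and all the $\zeta_I$ are $O(\exp(-A\ell))$ for every $A$. The collating formula \cite[\S\,9]{BT} gives a form
\[
\zeta=\sum_{j\geq0}\ \sum_{1\le i_0,\dots,i_j\le N}\pm\,\rho_{i_0}\,d\rho_{i_1}\wedge\dots\wedge d\rho_{i_j}\wedge\zeta_{i_0\dots i_j}
\]
on $X$ such that $\iota^*T\varpi-d\zeta$ vanishes on $\{\ell>2\}$ and represents $\Theta[\varpi]$. Both $\zeta$ and $d\zeta$ are rapidly decreasing. So $\lambda(\zeta\wedge\varpi')$ and its differential are integrable. Since $X$ is complete, Stokes' theorem gives $\int_X\lambda(d\zeta\wedge\varpi')=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:RS}}

By the branching law, balancedness says that there is a non-zero $\bH$-invariant functional $\lambda$ on $V_\Sigma\otimes V_\Psi$. Fix one, depending only on these modules. Form $T$ at a place $\p$ at which the pair is separated. We use the standard theory of Rankin--Selberg integrals, for which see \cite{Cog}.

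For a finite place $v$ of norm $q_v$ and Whittaker functions $W_v$, $W'_v$ of $\Sigma_v^\natural$, $\Psi_v^\natural$, the function
\[
L(s,\Sigma_v\times\Psi_v)^{-1}\int_{U_N(F_v)\backslash\bH(F_v)}W_v(\iota(h))W_v'(h)|\det h|^s\,dh
\]
is a Laurent polynomial in $q_v^{-s}$. Let $Z_v(W_v,W'_v)$ be its value at $0$. The form $Z_v$ is not identically zero, and $Z_f=\prod_vZ_v$ is defined. Apply $\sigma$ to the coefficients of the Laurent series, and substitute $h\mapsto\operatorname{diag}(u_\sigma^{N},\dots,u_\sigma)h$. This gives
\begin{equation}\label{E:local}
Z_f(t_\sigma W,t_\sigma W')=\sigma\bigl(\omega_\Psi(u_\sigma)Z_f(W,W')\bigr).
\end{equation}

Let $W_\p$ and $W'_\p$ be the normalized spherical vectors. As $Z_\p$ is $\bH(F_\p)$-invariant, $Z_\p(TW_\p,W'_\p)$ is the value of $z$ at the Satake parameters of $\Sigma^\natural_\p$ and of the dual of $\Psi^\natural_\p$. The parameters of $\Sigma^\natural_\p\times\Psi^\natural_\p$ are $q^{1/2}$ times those of $\Sigma_\p\times\Psi_\p$, so none equals $q^{\pm1/2}$. Hence this value is non-zero. We can therefore choose $W\in\cW(\Sigma_f^\natural)$ and $W'\in\cW(\Psi_f^\natural)$, spherical at $\p$, with $Z_f(TW,W')\ne0$. Choose $\cK$ and $\cK'$ fixing them.

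Let $\varphi\in\Sigma^\natural$ be spherical at $\p$, and let $\varphi'\in\Psi^\natural$. By Lemma \ref{L:T}, the constant terms of $T\varphi$ along the standard maximal parabolic subgroups vanish on the mirabolic subgroup $U_{N+1}(\A)\bH(\A)$. This is the only cuspidality used in the Fourier expansion of Piatetski-Shapiro and Shalika on that subgroup. So
\[
T\varphi(\iota(h))=\sum_{\gamma\in U_N(F)\backslash\bH(F)}W_{T\varphi}(\iota(\gamma h)).
\]
By the estimate in Step 3 above, $T\varphi\circ\iota$ is rapidly decreasing. Thus
\[
\int_{\bH(F)\backslash\bH(\A)}T\varphi(\iota(h))\,\varphi'(h)\,|\det h|^s\,dh
\]
is entire, and for large $\operatorname{Re}s$ it unfolds to the product of the local integrals. The archimedean integrals are holomorphic at $0$, since the pair is critical. Proposition \ref{P:symbol} now gives
\begin{equation}\label{E:pairing}
\operatorname{vol}(\cK')\int_X\lambda\bigl(\Theta\Phi_{\Sigma,\eps}(W)\cup\Phi_{\Psi,\eps'}(W')\bigr)=Z_\infty\cdot Z_f(TW,W')\cdot L(0,\Sigma\times\Psi).
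\end{equation}
Here $Z_\infty$ is the value, on our fixed generators, of the pairing between bottom degree relative Lie algebra cohomology groups defined by $\lambda$ and the archimedean integrals.

Sun \cite{Sun} proved that this pairing is non-zero at each real or complex place. At a real place, a reflection in $\mathrm O(N)$ acts on the top exterior power of $\mathfrak{gl}_N/\mathfrak{so}_N$ by $(-1)^{N-1}$. So the pairing is supported on the signatures with $\eps\eps'=(-1)^{N-1}$, and $Z_\infty\ne0$.

Formula \eqref{E:pairing} also holds for $t_\sigma W$, $t_\sigma W'$ and the conjugate of $\lambda$, with a constant $Z_{\infty,\sigma}\ne0$. The map $\Theta$, the cup product and evaluation on the fundamental class commute with $\sigma$, and $T$ commutes with $t_\sigma$. Apply $\sigma$ to \eqref{E:pairing}, and use \eqref{E:period} and \eqref{E:local}. The theorem follows with $C_\sigma=Z_{\infty,\sigma}/\sigma(Z_\infty)$. \qed

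\section{Proof of the main result}

\subsection{Known results}

We use the following theorem to pass between twists and between critical points. In it, $\chi$ is any finite order Hecke character. The $\Omega^\eps$ are non-zero constants, defined also for the conjugate representations, that are independent of $m$ and $\chi$.

\begin{thm}\label{T:known}
\noindent
\begin{itemize}
\item[(1)] {\rm(Li--Liu--Sun \cite{LLS})} Let $\Sigma\in\cT_{N+1}$ and $\Psi\in\cT_N$ be cuspidal. There are constants $\Omega^\eps$ such that, whenever $(\Sigma,\Psi\otimes\nm^m)$ is balanced,
\[
L(m,\Sigma\times\Psi\otimes\chi)\sim\bigl((2\pi i)^{dm}G(\chi)\bigr)^{N(N+1)/2}\,\Omega^{\eps(m,\chi)}.
\]
\item[(2)] {\rm(Grobner--Raghuram \cite{GR}, Jiang--Sun--Tian \cite{JST}, Jiang--Liu--Sun--Tian \cite{JLST})} Let $F$ be totally real. Let $\Sigma\in\cT_{2N}$ be cuspidal, and suppose that there is $\xi\in\cT_1$ such that $L(s,{}^\sigma\Sigma,\wedge^2\otimes{}^\sigma\xi^{-1})$ has a pole at $s=1$ for all $\sigma$. There are constants $\Omega^\eps$ such that, for all critical $m$,
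\[
L(m,\Sigma\otimes\chi)\sim\bigl((2\pi i)^{dm}G(\chi)\bigr)^{N}\,\Omega^{\eps(m,\chi)}.
\]
\end{itemize}
\end{thm}

Dihedral $\Pi$ are treated in Proposition \ref{P:dihedral}. From now on $\Pi$ is not dihedral.

If $F$ is totally real, then every $\Sym^a\Pi$ is cuspidal automorphic by Newton--Thorne \cite{NT}. For any $F$, the lifts with $a\le4$ exist by \cite{GJ}, \cite{KS1}, \cite{Kim}, \cite{He2}, and they are cuspidal. Otherwise, by \cite{KS2}, over $F$ or a quadratic extension the symmetric cube would be a sum of two finite order twists of $\Pi\otimes\omega$. That is impossible, because its Hodge numbers are distinct.

So part (2) of Theorem \ref{T:main} is a case of part (3). In all cases we may assume that $\Sym^a\Pi\in\cT_{a+1}$ is cuspidal for $a\le r+1$.

\subsection{An auxiliary dihedral representation}

Choose an imaginary quadratic field $\K_0\subset\C$ that does not embed in $F$, and put $\K=F\otimes\K_0$. Let $c$ be the non-trivial automorphism of $\K/F$, and $\eta$ the associated quadratic character. A subscript $\K$ denotes base change.

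\begin{lemma}\label{L:dihedral}
There is an algebraic Hecke character $\phi$ of $\K$ whose automorphic induction $\Pi'$ is cuspidal and has the same archimedean component and central character as $\Pi$.
\end{lemma}

\begin{proof}
For an embedding $\tilde\tau$ of $\K$ above $\tau$, put $x_{\tilde\tau}=\frac12(w-k_\tau)$ if $\tilde\tau$ is the identity on $\K_0$, and $x_{\tilde\tau}=\frac12(w+k_\tau)$ otherwise. Since all conjugates of $\Pi$ lie in $\cT_2$, we have $k_{\sigma\tau}=k_{\sigma\bar\tau}$. Hence $x_{\sigma\tilde\tau}+x_{\sigma\overline{\tilde\tau}}=w$ for all $\sigma$. By Weil's criterion, the $x_{\tilde\tau}$ are the Hodge numbers of an algebraic Hecke character $\phi$. Its induction is cuspidal, with archimedean component $\Pi_\infty$ and central character $\eta\cdot\phi|_{\A^\times}$.

The character $\nu=\omega\eta/\phi|_{\A^\times}$ is trivial on $F_\infty^\times$. It remains to extend $\nu$ to a finite order Hecke character of $\K$, by which we then twist $\phi$. Choose a $c$-stable open subgroup $J\subset\widehat{\mathcal O}_\K^\times$ such that $-1\notin J$ and $\nu$ is trivial on $J\cap\A_f^\times$. By Chevalley's theorem on units, there is a $c$-stable open $J'\subset J$ such that every global unit in $J'$ is the square of a global unit in $J$.

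Suppose that $a\in\A^\times$ lies in $y\,\K_\infty^\times J'$ with $y\in\K^\times$. Then $y/y^c=e^2$ for a global unit $e\in J$. As $ee^c=\pm1$ lies in $J$, it equals $1$. So $y/e\in F^\times$, and $\nu(a)=1$. Thus $\nu$ factors through the image of $\A^\times$ in the finite group $\A_\K^\times/\K^\times\K^\times_\infty J'$, and it extends to that group.
\end{proof}

Put $\phi_1=\phi$, $\phi_2=\phi^c$ and $\mu=\omega\eta$. By \eqref{E:odd}, and since $\K$ is totally imaginary,
\begin{equation}\label{E:signs}
\eps(\mu)=1,\qquad\eps(\eta)=-1 .
\end{equation}

\subsection{An identity of virtual representations}\label{SS:ring}

The parameters of $\Pi'$ take values in the normalizer $\mathcal N$ of the diagonal torus of $\GL_2(\C)$. We regard $\phi_1,\phi_2$ as the standard characters of the torus, and $\omega,\eta,\mu$ as characters of $\mathcal N$. Let $\cR'$ be the graded subring of the representation ring of $\mathcal N$ with basis
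\[
Y_{ij}=\operatorname{Ind}(\phi_1^i\phi_2^j)\quad(i>j\ge0),\qquad \mu^j,\ \mu^j\eta\quad(j\ge0).
\]
These have degrees $i+j$ and $2j$ respectively. Let $\cR=\cR'[S_1]$ be the polynomial ring in a variable $S_1$ of degree one, which stands for $\Pi$. Put $S_1'=Y_{10}$, which stands for $\Pi'$. The symmetric powers $S_a$ and $S_a'$ are given by
\[
\sum_aS_au^a=\frac1{1-S_1u+\omega u^2},\qquad\sum_aS'_au^a=\frac1{1-S'_1u+\omega u^2}.
\]
Put $\Delta_a=S_a-S_a'$. For $a\geq 1$ it is monic of degree $a$ in $S_1$ and divisible by $\Delta_1$.

\begin{lemma}\label{L:identity}
The element
\[
\Delta_n-\Delta_1\Bigl(r_+\,\mu^r+r_-\,\mu^r\eta+\sum_{i>j,\ i+j=2r}(i+1)(j+1)Y_{ij}\Bigr)
\]
is an integral combination of elements $\Delta_a\Delta_bY$. Here $1\le b\le a\le r+1$ and $a-b\le1$, and $Y$ is a basis element of $\cR'$ of degree $n-a-b$.
\end{lemma}

\begin{proof}
Subtracting the two generating series gives
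\[
\Delta_n=\Delta_1\sum_{a+b=2r}S_aS_b'\equiv\Delta_1\sum_{a+b=2r}S'_aS'_b\pmod{\Delta_1^2}.
\]
The last sum is the coefficient of $u^{2r}$ in $(1-S_1'u+\omega u^2)^{-2}$. On the torus it equals $\sum_{i+j=2r}(i+1)(j+1)\phi_1^i\phi_2^j$. At $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, where $\mu=1$ and $\eta=-1$, its trace is the coefficient of $u^{2r}$ in $(1-u^2)^{-2}$, which is $r+1$. So the multiplicities of $\mu^r$ and $\mu^r\eta$ have sum $(r+1)^2$ and difference $r+1$. They are therefore $r_+$ and $r_-$.

Thus the element in the lemma lies in $\Delta_1^2\cR$ and is homogeneous of degree $n$. For $2\le e\le n$, the product $\Delta_{\lceil e/2\rceil}\Delta_{\lfloor e/2\rfloor}$ lies in $\Delta_1^2\cR$ and is monic of degree $e$ in $S_1$. Subtract homogeneous $\cR'$-multiples of these products to lower the degree in $S_1$. What remains is a multiple of $\Delta_1^2$ of degree at most one in $S_1$, so it is zero.
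\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\subsubsection{One twist in each signature}\label{SSS:one}

Since all $\kappa_\tau\ge3$, there is a non-central critical point $m$. Fix it, and put $t=m-\frac{nw}2$. Then $-\frac{k_\tau}2<t\le\frac{k_\tau}2$ and $t\ne\frac12$. Fix also a signature $\eps$. We prove Conjecture \ref{C:Deligne} at $m$ for one $\chi$ with $\eps(m,\chi)=\eps$.

Let $\chi$ have this signature, and put $\xi=\chi\nm^m$. Every $Z\in\cR$ defines an Euler product $L(s,Z\otimes\xi)$, and sums in $\cR$ go to products. The part of $\cR$ of degree $n$ is spanned by elements $S_aS_bY$ with $a,b\le r+1$ and $Y$ a basis element of $\cR'$. For such an element we get the Rankin--Selberg $L$-function of a pair over $F$ if $Y$ is a character, and of a pair over $\K$ if $Y=Y_{ij}$. The pair has $w'=-2t$, and its sums of Hodge numbers are of the form $-t+ek_\tau/2$ with $e$ odd. So it is critical and non-central. By Lemma \ref{L:nonzero},
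\[
\cL(Z)=L(0,Z\otimes\xi)
\]
is a well-defined homomorphism from the part of $\cR$ of degree $n$ to $\C^\times$. The same holds for the conjugate data.

We shall apply Corollaries \ref{C:cross} and \ref{C:outer} to finitely many pairs, all with $w'=-2t$. In each pair exactly one member is twisted by $\chi$. We choose $\chi$ so that all of them are separated. Start with any $\chi$ of the right signature, and fix a place $\p$ at which all the data are unramified. Separatedness at $\p$, or at a place of $\K$ above $\p$, excludes only finitely many values of $\chi(\p)$. Multiply $\chi$ by the composite of the norm with an even Dirichlet character whose conductor is a high power of a fixed prime not divisible by $\p$. In this way $\chi(\p)$ can be given arbitrarily large order without changing the signature.

The following test for balancedness is immediate from $-\frac{k_\tau}2<t\le\frac{k_\tau}2$.
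\begin{itemize}
\item[($*$)] A pair in $\cT_{N+1}\times\cT_N$ is balanced if, at every embedding, its two sets of Hodge numbers are arithmetic progressions with difference $k_\tau$ whose midpoints add up to $-t$.
\end{itemize}

We first show that, for $a$, $b$ and $Y$ as in Lemma \ref{L:identity},
\begin{equation}\label{E:square}
\cL(\Delta_a\Delta_bY)\sim1 .
\end{equation}
Suppose that $Y$ is a character. Then $a+b$ is odd, so $a=b+1$. Take $\Sigma=\Sym^a\Pi$ and $\Psi=\Sym^b\Pi\otimes Y\xi$, and define $\Sigma',\Psi'$ in the same way from $\Pi'$. These pairs satisfy ($*$), and their cross ratio is $\cL(\Delta_a\Delta_bY)$. So Corollary \ref{C:cross} gives \eqref{E:square}.

Suppose that $Y=Y_{ij}$. We work over $\K$. The character $\theta=\phi_1/\phi_2$ has $w(\theta)=0$ and Hodge numbers $\pm k_\tau$. The representation $\Sym^a\Pi_\K\otimes\phi_2^{-a}$ has the same archimedean component as $1\boxplus\theta\boxplus\dots\boxplus\theta^a$. Put
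\begin{align*}
\Sigma&=(\Sym^a\Pi_\K\otimes\phi_2^{-a})\ \boxplus\mathop{\boxplus}_{\substack{-n\le e\le n\\ e\notin[0,a]}}\theta^e,\\
\Psi&=\Bigl((\Sym^b\Pi_\K\otimes\phi_2^{-b}\theta^i)\ \boxplus\mathop{\boxplus}_{\substack{-r\le e\le n+r\\ e\notin[i,i+b]}}\theta^e\Bigr)\otimes\phi_2^n\xi_\K .
\end{align*}
Define $\Sigma',\Psi'$ by replacing $\Pi$ with $\Pi'$. Then $\Sigma,\Sigma'\in\cT_{2n+1}$ and $\Psi,\Psi'\in\cT_{2n}$, with $\Sigma_\infty=\Sigma'_\infty$ and $\Psi_\infty=\Psi'_\infty$. The Hodge numbers form progressions with difference $k_\tau$ and midpoints $0$ and $\frac{nw}2-m$, so ($*$) holds. The added characters cancel in the cross ratio. What is left is the value at $0$ of the $L$-function over $\K$ of $\Delta_a\Delta_b\,\phi_1^i\phi_2^j\,\xi_\K$, which is $\cL(\Delta_a\Delta_bY_{ij})$. Corollary \ref{C:cross} over $\K$ gives \eqref{E:square}.

Next we show that
\begin{equation}\label{E:outer}
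\cL(\Delta_1Y_{ij})\sim1\qquad(i>j,\ i+j=2r).
\end{equation}
Let $\Upsilon\in\cT_2$ be the automorphic induction of $\phi_1^i\phi_2^j\xi_\K$. The Hodge numbers of $\Upsilon\boxplus\mu^r\xi$ are $rw-m$ and $rw-m\pm(i-r)k_\tau$, where $i-r\ge1$. Those of $\Pi$ are $\frac12(w\pm k_\tau)$. Hence $(\Upsilon\boxplus\mu^r\xi,\Pi)$ and $(\Pi,\mu^r\xi)$ are balanced, and Corollary \ref{C:outer} gives \eqref{E:outer}.

Lemma \ref{L:identity}, \eqref{E:square} and \eqref{E:outer} yield
\[
\cL(\Delta_n)\sim\cL(\Delta_1\mu^r)^{r_+}\,\cL(\Delta_1\mu^r\eta)^{r_-}.
\]
The factors on the right are ratios of standard $L$-values of $\Pi$ and $\Pi'$ at the critical point $m-rw$. By \eqref{E:GL2} and \eqref{E:signs}, we obtain
\[
\frac{L(m,\Sym^n\Pi\otimes\chi)}{L(m,\Sym^n\Pi'\otimes\chi)}\sim\left(\frac{c^\eps(\Pi)}{c^\eps(\Pi')}\right)^{r_+}\left(\frac{c^{-\eps}(\Pi)}{c^{-\eps}(\Pi')}\right)^{r_-}=\frac{c^\eps(\Sym^n\Pi)}{c^\eps(\Sym^n\Pi')}.
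\]
Conjecture \ref{C:Deligne} holds for $\Pi'$ by Proposition \ref{P:dihedral}. So it holds for $\Pi$ at $(m,\chi)$, and the $L$-value there is non-zero.

\subsubsection{All twists and all critical points}

Now let $\chi$ and the critical point $m$ be arbitrary. The Clebsch--Gordan formula gives
\[
L(s,\Sym^n\Pi\otimes\chi)=\frac{L(s,\Sym^{r+1}\Pi\times\Sym^r\Pi\otimes\chi)}{L(s,\Sym^r\Pi\times\Sym^{r-1}\Pi\otimes\omega\chi)}.
\]
By ($*$), Theorem \ref{T:known}(1) applies to the numerator and the denominator at every critical $m$. As $r_+-r_-=r+1$, there are constants $\Omega^\eps$ such that
\begin{equation}\label{E:twists}
L(m,\Sym^n\Pi\otimes\chi)\sim\bigl((2\pi i)^{dm}G(\chi)\bigr)^{r+1}\,\Omega^{\eps(m,\chi)}
\end{equation}
whenever the denominator is non-zero at $m$. By Lemma \ref{L:nonzero}, this includes all non-central $m$. Evaluating \eqref{E:twists} at the pairs $(m,\chi)$ of \S\,\ref{SSS:one} shows that $\Omega^\eps\sim c^\eps(\Sym^n\Pi)$ for every $\eps$. This proves (3), and hence (2).

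Finally let $F$ be totally real. The exterior square $L$-function of $\Sym^n\Pi$ twisted by $\omega^{-n}$ is
\[
\zeta_F(s)\prod_{j=1}^rL(s,\Sym^{4j}\Pi\otimes\omega^{-2j}).
\]
The factors with $j\ge1$ belong to unitary cuspidal representations, so they are non-zero at $s=1$. Hence the product has a pole there, and the same is true for all conjugates of $\Pi$. Theorem \ref{T:known}(2) now gives a relation \eqref{E:twists} valid for all critical $m$. As before, \S\,\ref{SSS:one} identifies its constants. This proves (1). \qed

\appendix
\section{Deligne's periods in the dihedral case}\label{S:appendix}

An algebraic Hecke character $\beta$ of a number field $\K$, with values in a number field $E$, has a motive $M(\beta)$ for absolute Hodge cycles. It is unique among CM motives, and so it is compatible with products and with conjugation \cite{Sch}. We use Deligne's conjecture for these motives: \emph{if $0$ is critical for $\beta$, then $L(0,\beta)\in E\otimes\C$ is an $E$-multiple of $c^+(\Res_{\K/\Q}M(\beta))$.} This is a theorem of Blasius \cite{Bla} for CM fields, which suffices when $F$ is totally real, and of Kufner \cite{Kuf} in general.

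\begin{prop}\label{P:dihedral}
Conjecture \ref{C:Deligne} holds if $\Pi$ is induced from a Hecke character $\phi$ of a quadratic extension $\K/F$.
\end{prop}

\begin{proof}
The character $\phi$ is algebraic. Take $E$ to contain the values of $\phi$ and $\chi$. Put $M=\Res_{\K/F}M(\phi)$ and $\xi=M(\chi)(m)$. Then $\det M=M(\omega_0)(-w)$. The motive $M_n=\Sym^nM\otimes\xi$ is the direct sum of the motives
\[
\Res_{\K/F}M\bigl(\phi^i(\phi^c)^j\chi_\K\bigr)(m),\qquad i>j\geq0,\quad i+j=n.
\]
So $L(m,\Sym^n\Pi\otimes\chi)\sim c^+(\Res_{F/\Q}M_n)$. We compute this period in $(E\otimes\C)^\times/E^\times$, allowing $r=0$ as well. The computation applies to any motive of rank two with these Hodge numbers and this determinant.

Choose $E\otimes F$-bases of the de Rham realizations of $M$ and $\xi$. For $M$, take one adapted to the step $\mathrm{Fil}^{m-rw}$ of the Hodge filtration, which is free of rank one by \eqref{E:critical}. Choose $E$-bases of the Betti realizations, matched by complex conjugation at the complex places. Let $\delta_\tau(\cdot)$ be the determinant of the comparison isomorphism at $\tau$. Deligne's period map is a direct sum over the archimedean places, and the de Rham quotient of $M_n$ has rank $r+1$ over $E\otimes F$. Hence
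\[
c^+(\Res_{F/\Q}M_n)=\mathfrak d^{-(r+1)}\prod_{v\mid\infty}c_v(M_n),
\]
where $\mathfrak d$ is a square root of the discriminant of $F$ and $c_v$ is the determinant of the summand at $v$. We claim that
\begin{equation}\label{E:local period}
c_v(M_n)=c_v^{\eps_v}(M)^{r_+}\,c_v^{-\eps_v}(M)^{r_-}\prod_{\tau\mid v}\delta_\tau(M)^{r_-}\delta_\tau(\xi)^{r+1}.
\end{equation}
At a real place, $c_v^\pm(M)$ are the usual two periods, and \eqref{E:local period} is the linear algebra of \cite[Proposition 7.7]{Del}.

Let $v=\{\tau,\bar\tau\}$ be complex. The de Rham coordinates at $\tau$ and at $\bar\tau$ give linear forms $l_1,l_1'$ and $l_2,l_2'$ on the Betti realization, with $l_1$ and $l_2$ vanishing on the filtration. Here both $c^\pm_v(M)$ mean $\gamma=l_1\wedge l_2$. Apart from the contribution of $\xi$, the left side of \eqref{E:local period} is the determinant of the forms $l_1^{n-j}(l_1')^j$ and $l_2^{n-j}(l_2')^j$ for $0\le j\le r$. We have
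\[
l_1'\equiv\gamma^{-1}\delta_\tau(M)\,l_2\pmod{l_1},\qquad l_2'\equiv-\gamma^{-1}\delta_{\bar\tau}(M)\,l_1\pmod{l_2}.
\]
A triangular change of basis leads to the forms $l_1^{n-j}l_2^j$ for $0\le j\le n$. So the determinant is
\[
\pm\bigl(\gamma^{-2}\delta_\tau(M)\delta_{\bar\tau}(M)\bigr)^{r_-}\,\gamma^{n(n+1)/2}.
\]
Since $\frac{n(n+1)}2-2r_-=r_++r_-$, this proves \eqref{E:local period}.

The product $\prod_\tau\delta_\tau(M(\chi))$ is the period of the tensor induction of $M(\chi)$ to $\Q$, which is the Artin motive of $\chi|_{\A_\Q^\times}$. By \cite[\S\,6]{Del},
\[
\prod_\tau\delta_\tau(\xi)=(2\pi i)^{dm}G(\chi),\qquad\prod_\tau\delta_\tau(M)=(2\pi i)^{-dw}G(\omega_0).
\]
The case $r=0$ and \eqref{E:GL2} now give $c^\eps(\Pi)\sim\mathfrak d^{-1}\prod_vc_v^{\eps_v}(M)$. Finally $r_++r_--(r+1)=r(r+1)$ is even, and $\mathfrak d^2\in\Q$. So the product of \eqref{E:local period} over $v$ gives
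\[
c^+(\Res_{F/\Q}M_n)\sim\bigl((2\pi i)^{dm}G(\chi)\bigr)^{r+1}\,c^{\eps(m,\chi)}(\Sym^n\Pi).\qedhere
\]
\end{proof}

\begin{thebibliography}{BLZZ}

\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang and X. Zhu, \emph{Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).

\bibitem[Bla]{Bla} D. Blasius, \emph{On the critical values of Hecke $L$-series}, Ann. of Math. 124 (1986).

\bibitem[BT]{BT} R. Bott and L. Tu, \emph{Differential forms in algebraic topology}, Springer, 1982.

\bibitem[Ch1]{Ch1} S.-Y. Chen, \emph{On Deligne's conjecture for symmetric fifth $L$-functions of modular forms}, arXiv preprint, December 2021.

\bibitem[Ch2]{Ch2} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.

\bibitem[Ch3]{Ch3} S.-Y. Chen, \emph{Algebraicity of critical values of triple product $L$-functions in the balanced case}, Pacific J. Math. 321 (2022).

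\bibitem[Clo]{Clo} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Cog]{Cog} J. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, in Fields Inst. Monogr. 20, 2004.

\bibitem[Del]{Del} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, part 2, 1979.

\bibitem[FS]{FS} J. Franke and J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).

\bibitem[GH]{GH} P. Garrett and M. Harris, \emph{Special values of triple product $L$-functions}, Amer. J. Math. 115 (1993).

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

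\bibitem[Gra]{Gra} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem[Gro]{Gro} H. Grobner, \emph{Rationality for isobaric automorphic representations: the CM-case}, Monatsh. Math. 187 (2018).

\bibitem[GR]{GR} H. Grobner and A. Raghuram, \emph{On the arithmetic of Shalika models and the critical values of $L$-functions for $\GL_{2n}$}, Amer. J. Math. 136 (2014).

\bibitem[Har]{Har} G. Harder, \emph{Period integrals of Eisenstein cohomology classes and special values of some $L$-functions}, in Number theory related to Fermat's last theorem, Birkh\"auser, 1982.

\bibitem[He1]{He1} G. Henniart, \emph{Sur la conjecture de Langlands locale pour $\GL_n$}, J. Th\'eor. Nombres Bordeaux 13 (2001).

\bibitem[He2]{He2} G. Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009).

\bibitem[Hid]{Hid} H. Hida, \emph{On the critical values of $L$-functions of $\GL(2)$ and $\GL(2)\times\GL(2)$}, Duke Math. J. 74 (1994).

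\bibitem[IY]{IY} A. Ichino and S. Yamana, \emph{Periods of automorphic forms: the case of $\GL_{n+1}\times\GL_n$}, Compos. Math. 151 (2015).

\bibitem[JLST]{JLST} D. Jiang, D. Liu, B. Sun and F. Tian, \emph{On the Blasius--Deligne conjecture for the standard $L$-functions of symplectic type}, arXiv:2509.00434.

\bibitem[JST]{JST} D. Jiang, B. Sun and F. Tian, \emph{Period relations for standard $L$-functions of symplectic type}, arXiv:1909.03476.

\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[KS1]{KS1} H. Kim and F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).

\bibitem[KS2]{KS2} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).

\bibitem[Kuf]{Kuf} H.-U. Kufner, \emph{Deligne's conjecture on the critical values of Hecke $L$-functions}, arXiv:2406.06148.

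\bibitem[LLS]{LLS} J.-S. Li, D. Liu and B. Sun, \emph{Period relations for Rankin--Selberg convolutions for $\GL(n)\times\GL(n-1)$}, Compos. Math. 160 (2024).

\bibitem[LV]{LV} E. Lindenstrauss and A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, Ann. of Math.; arXiv:2212.03595.

\bibitem[Rag]{Rag} A. Raghuram, \emph{Critical values of Rankin--Selberg $L$-functions for $\GL_n\times\GL_{n-1}$ and the symmetric cube $L$-functions for $\GL_2$}, Forum Math. 28 (2016).

\bibitem[Roh]{Roh} D. Rohrlich, \emph{Nonvanishing of $L$-functions for $\GL(2)$}, Invent. Math. 97 (1989).

\bibitem[Sch]{Sch} N. Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math. 1301, Springer, 1988.

\bibitem[Sha]{Sha} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

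\bibitem[Shi]{Shi} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem[Sun]{Sun} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).

\end{thebibliography}

\end{document}
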